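\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\tG}{\widetilde\Gamma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\title{Gap theorems in several variables, algebraic curves and analytic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The gap problem asks which closed sets support a non-zero measure whose Fourier transform vanishes on an open set. We show that in $\R^d$ such measures are accounted for by complex curves. For discrete sets of finite linear density we solve the problem completely. The support of the measure must lie on a real algebraic curve, whose degree obeys a sharp bound, and for separated sets the size of the gap is given by Beurling--Malliavin densities along the branches of the curve. For arbitrary closed sets we give a criterion in terms of analytic discs, exact up to an arbitrarily small complex displacement. For uniformly continuous weights the criterion is exact, and it extends the gap theorem of de Branges to all dimensions.
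\end{abstract}

\maketitle

\section{Introduction and background}

\subsection{Introduction}
A finite complex measure $\mu$ on $\R^d$ has a \emph{spectral gap} if its Fourier transform
$$\hat\mu(\xi)=\int e^{i\xi\cdot x}\,d\mu(x)$$
vanishes on a non-empty open set. For a closed set $X\subset\R^d$, let $G(X)$ be the supremum of the diameters of the balls on which $\hat\mu$ vanishes, taken over all non-zero $\mu$ supported on $X$. We put $G(X)=0$ if there are no such balls. The gap problem is to decide when $G(X)>0$ and, if possible, to compute $G(X)$. Its weighted form asks for which $\omega\ge0$ a non-zero measure with a spectral gap can satisfy $\int e^{\omega}d|\mu|<\infty$.

On the line both questions have been answered. Following work of Levinson \cite{Lev} and Beurling \cite{Beu}, de Branges \cite{dB} showed that for uniformly continuous $\omega$ the required condition is
\begin{equation}\label{logint}
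\int\frac{\omega(t)}{1+t^2}\,dt<\infty .
\end{equation}
Mitkovski and Poltoratski \cite{MP} proved that $G(\Lambda)=2\pi D_*(\Lambda)$ for separated sequences, where $D_*$ is the interior Beurling--Malliavin density, and used this to describe P\'olya sequences. Poltoratski then found $G(X)$ for all closed $X\subset\R$ \cite{P1} and solved the related type problem \cite{P2}.

Much less is known for $d\ge2$. A proper convex cone carries no measure with a gap, see Shapiro \cite{Sh}. Holmgren's theorem restricts the asymptotic directions of the support \cite[\S\S8.4--8.5]{H1}. Lev and Olevskii \cite{LO}, who needed a gap theorem for their work on quasicrystals, pointed out that a gap does not force positive density: $\Z\times\{0\}$ has $G=2\pi$. The same set shows that the link with P\'olya's problem is lost, since $z_2$ is bounded on it. Recent progress in several variables concerns the opposite problem of constructing rapidly decaying functions with bounded spectrum, see \cite{Co,Va,Be,We}. We know of no earlier necessary and sufficient condition for the gap problem when $d\ge2$, either for sequences or for general regular weights.

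In this paper we show that the example $\Z\times\{0\}$ is typical, in that a spectral gap is always accompanied by a complex curve. Suppose first that the support of $\mu$ has $O(R)$ points in the ball of radius $R$, which is the slowest growth that a gap allows. We prove that the support then lies on an \emph{algebraic} curve. This leads to the formula
$$G(\Lambda)=2\pi\,\sup_\Gamma\,\min_j\,D_*(\Lambda_{\Gamma,j})$$
for every separated set $\Lambda\subset\R^d$ of such growth. Here $\Gamma$ runs over the irreducible real algebraic curves all of whose branches at infinity are real and have asymptotes, and $\Lambda_{\Gamma,j}$ is the part of $\Lambda$ on the $j$-th branch. See Theorems A and B.

For larger sets, and for weights, algebraic curves have to be replaced by analytic discs, see Theorem C. In particular, a uniformly continuous weight $\omega$ admits a measure with a spectral gap if and only if $\omega$ is integrable over the boundary of one disc of a certain kind. Lines are among these discs, and for them the integral is \eqref{logint}. We show by an example that lines alone are not enough. For general closed sets our necessary condition and our sufficient condition differ by an arbitrarily small displacement in $\C^d$, and we do not obtain a formula for $G(X)$.

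The algebraicity theorem may be viewed as an analytic relative of the principle that small Cayley--Bacharach sets lie on curves of low degree, see \cite{EGH,LU}. Its proof is different from the algebraic ones and rests on a determinant estimate for Blaschke--Potapov products \cite{Pot}. The proof of Theorem C combines H\"ormander's $\bar\partial$-estimate, used with an increasing sequence of weights as in Taylor \cite{Ta}, with Poletsky's theorem on discs \cite{Pol}. The way in which we attach discs to one another comes from \cite{Pol,BS}.

\subsection{Background}
We write $z=x+iy$ for points of $\C^d$ and $z\cdot w=\sum z_jw_j$. Normalized Lebesgue measure on the unit circle $\T=\partial\D$ is denoted by $m$, and $P[\nu]$ is the Poisson integral of $\nu$. For Hardy spaces we refer to \cite{Ga}. We will use Kolmogorov's inequality
$$\|f\|_{L^p(m)}\le C_p\big(|f(0)|+\|\im f\|_{L^1(m)}\big),\qquad 0<p<1,$$
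for $f$ holomorphic in $\D$ and continuous in $\overline\D$.

A set is \emph{discrete} if it has finitely many points in each ball, and \emph{separated} if the distances between its points are bounded away from zero. For a discrete $\Lambda\subset\R^d$ put
$$N_\Lambda(R)=\sum_{\lambda\in\Lambda}\log^+\frac{R}{\max(1,|\lambda|)},\qquad D(\Lambda)=\liminf_{R\to\infty}\frac{N_\Lambda(R)}{2R}.$$
We call $D(\Lambda)$ the \emph{linear density} of $\Lambda$. It is finite if $\Lambda$ has $O(R)$ points in the ball of radius $R$, and $D(\Z)=1$.

For a discrete $\Lambda\subset\R$, the density $D_*(\Lambda)$ is the supremum of those $c\ge0$ for which some subset of $\Lambda$ has a signed counting function $n(t)$ with $\int|n(t)-ct|(1+t^2)^{-1}dt<\infty$. Disjoint intervals $I_n$ form a \emph{long} family if $\sum|I_n|^2/(1+\dist^2(0,I_n))=\infty$. We need three known results.

\begin{thmI}[\cite{MP}; see also \cite{P1,BBU}]
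(i) If $\Lambda\subset\R$ is separated, then $G(\Lambda)=2\pi D_*(\Lambda)$. This number is zero if and only if $\#(\Lambda\cap I_n)=o(|I_n|)$ for some long family $\{I_n\}$.

(ii) If $\sigma$ is a finite measure on $\R$ and $\int(t-iy)^{-1}d\sigma(t)=O(e^{-a|y|})$ as $y\to\pm\infty$, then $\hat\sigma=0$ on $(-a,a)$.
\end{thmI}

\begin{thmII}[\cite{Pol,BS}]
Let $\psi:\C^d\to[0,\infty)$ be upper semicontinuous. Its largest plurisubharmonic minorant equals $\inf_f\int_\T\psi\circ f\,dm$ at the point $z$, where $f$ runs over the maps to $\C^d$ that are holomorphic near $\overline\D$ and satisfy $f(0)=z$.
\end{thmII}

\begin{thmIII}[{\cite[Theorem 4.4.2]{H2}}]
Let $\varphi$ be plurisubharmonic on $\C^d$ and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $\int|\alpha|^2e^{-\varphi}<\infty$. Then $\bar\partial v=\alpha$ has a solution with
$$\int|v|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|\alpha|^2e^{-\varphi}.$$
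\end{thmIII}

\subsection{Curves and discs}
Let $\Gamma\subset\C^d$ be an irreducible algebraic curve. Let $\tG$ be the normalization of its projective closure, a connected compact Riemann surface. The coordinates $z_1,\dots,z_d$ are meromorphic on $\tG$, and their poles are the \emph{ends} of $\Gamma$. The \emph{order} of an end is the largest order of a pole of the coordinates there. The orders add up to $\deg\Gamma$. Away from finitely many points we identify $\tG$ with $\Gamma$.

If $\Gamma$ is invariant under complex conjugation, then conjugation lifts to $\tG$, and an end is \emph{real} if it is a fixed point. We say that $\Gamma$ is \emph{split} if it is invariant under conjugation and all its ends are real and of order one. Lines and hyperbolas are split, while ellipses and parabolas are not.

At a real end $e_j$ of order one there is a unit vector $v_j\in\R^d$ such that $t_j=v_j\cdot z$ is a coordinate near $e_j$, with $t_j=\infty$ at $e_j$, and
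$$z=v_jt_j+O(1).$$
The points of this neighborhood with real $t_j$ and $|t_j|>r$ form a branch $\Gamma_j\subset\R^d$, which follows an asymptote in both directions. For a discrete set $\Lambda\subset\R^d$ put
$$\Lambda_{\Gamma,j}=\{v_j\cdot\lambda:\ \lambda\in\Lambda\cap\Gamma_j\}\subset\R .$$
Changing the large number $r$ changes this set by finitely many points. By Lemma \ref{basic} below, this does not affect $G(\Lambda_{\Gamma,j})$.

A \emph{singular disc} is a holomorphic map $\phi:\D\to\C^d$ such that $\im\phi=P[\nu]$, where $\nu$ is a finite $\R^d$-valued measure that is not absolutely continuous. Such a map has boundary values almost everywhere. We call the disc \emph{real} if these values lie in $\R^d$, which happens exactly when $\nu$ is singular. Thus the boundary function of a real singular disc is, up to a constant, the Hilbert transform of a non-zero singular vector measure. If $\nu$ is a point mass, the boundary of the disc is a line, and $m$ is carried to a Poisson measure on that line.

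\section{Results and proofs}

\subsection{Main results}
Our first theorem solves the gap problem for sets of finite linear density.

\begin{thmA}
Let $\Lambda\subset\R^d$ be discrete, with $D(\Lambda)<\infty$. Then
$$G(\Lambda)=\sup_\Gamma\,\min_j\,G(\Lambda_{\Gamma,j}),$$
where $\Gamma$ runs over the split curves and $j$ over the ends of $\Gamma$. If $\Lambda$ is separated, then
$$G(\Lambda)=2\pi\,\sup_\Gamma\,\min_j\,D_*(\Lambda_{\Gamma,j}).$$
\end{thmA}

Without separation, the numbers $G(\Lambda_{\Gamma,j})$ are given by the formula of \cite{P1}. With separation, Theorem I yields the following description.

\begin{cor}
A separated set $\Lambda\subset\R^d$ of finite linear density supports no non-zero measure with a spectral gap if and only if every split curve $\Gamma$ has an end $e_j$ such that $\#(\Lambda_{\Gamma,j}\cap I_n)=o(|I_n|)$ for some long family $\{I_n\}$.
\end{cor}

For instance, $G=0$ for the set $\{(n,2^{-|n|}):n\in\Z\}$, which meets every algebraic curve in a finite set. Also $G=0$ for $\{(n,1/n):n\ne0\}$, which occupies only one branch of the hyperbola. Adding the points $(1/n,n)$ to the latter set raises $G$ to $2\pi$.

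The main step towards Theorem A is a rigidity statement.

\begin{thmB}
Let $\mu\ne0$ be a finite measure on $\R^d$ whose support $S$ is discrete, with $D(S)<\infty$. Suppose that $\hat\mu$ vanishes on a ball of radius $a$. Then the Zariski closure of $S$ is a finite union of split curves, of total degree at most $\pi D(S)/a$.
\end{thmB}

Placing a measure on $\Z$ with a gap of length close to $2\pi$ on each of $\ell$ parallel lines shows that the constant $\pi$ is sharp. Using infinitely many sparse parallel lines, one sees that the theorem fails for every rate of growth faster than linear.

We turn to arbitrary sets and weights. For a Borel function $\omega:\R^d\to[0,\infty]$ and $r>0$ put
$$\omega_r(z)=\inf\{\omega(x'):\ x'\in\R^d,\ |z-x'|<r\},\qquad z\in\C^d .$$
This function is upper semicontinuous, and it is infinite when $|y|\ge r$.

\begin{thmC}
Let $\omega:\R^d\to[0,\infty]$ be a Borel function.
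\begin{itemize}
\item[(i)] Suppose that $\int_\T\omega\circ\phi\,dm<\infty$ for some real singular disc $\phi$. Then for every $a>0$ there is a measure $\mu\ne0$ with $\int e^\omega d|\mu|<\infty$ and $\hat\mu(\xi)=0$ for $|\xi|\le a$.
\item[(ii)] Suppose that some measure $\mu\ne0$ with $\int e^\omega d|\mu|<\infty$ has a spectral gap. Then for every $\e>0$ there is a singular disc $\phi$ with $\int_\T\omega_\e\circ\phi\,dm<\infty$.
\end{itemize}
\end{thmC}

Taking $\omega=0$ on $X$ and $\omega=\infty$ elsewhere, we obtain a gap theorem for sets.

\begin{cor}
Let $X\subset\R^d$ be closed. If some singular disc has almost all its boundary values in $X$, then $G(X)=\infty$. If $G(X)>0$, then for every $\e>0$ some singular disc has almost all its boundary values within distance $\e$ of $X$ in $\C^d$.
\end{cor}

The set $X=\Z$ shows that one cannot take $\e=0$. For regular weights the discrepancy disappears, and we also obtain a solution of the type problem for the corresponding densities.

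\begin{cor}\label{weights}
Let $\omega:\R^d\to[0,\infty)$ be uniformly continuous. The following are equivalent:
\begin{itemize}
\item[(i)] Some measure $\mu\ne0$ with $\int e^\omega d|\mu|<\infty$ has a spectral gap.
\item[(ii)] $\int_\T\omega\circ\phi\,dm<\infty$ for some real singular disc $\phi$.
\end{itemize}
If $e^{-\omega}$ is integrable, they are also equivalent to:
\begin{itemize}
\item[(iii)] For some (equivalently, every) $a>0$, the exponentials $e^{i\xi\cdot x}$, $|\xi|<a$, are incomplete in $L^2(e^{-\omega}dx)$.
\end{itemize}
\end{cor}

At the end of the paper we construct a Lipschitz weight on $\R^2$ that satisfies (ii), although the integral \eqref{logint} diverges along every line.

\subsection{Technical lemmas}
For $a>0$, let $\E_a$ be the space of entire functions on $\C^d$ such that $|F(z)|\le C(1+|z|)^Ne^{a|y|}$ for some $C$ and $N$. An \emph{$a$-measure} is a non-zero measure on $\R^d$ that has finite moments of all orders and annihilates $\E_a$.

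\begin{lemma}\label{basic}
(i) If $\mu\ne0$ and $\hat\mu$ vanishes on a ball of radius greater than $a$, then $b\mu$ is an $a$-measure for some Schwartz function $b$ without zeros.

(ii) Let $\mu$ be an $a$-measure and $p$ a polynomial. Then $\hat\mu(\xi)=0$ for $|\xi|\le a$, the measure $p\mu$ is zero or an $a$-measure, and $\supp\mu$ is infinite.

(iii) Let, in addition, $t=\xi\cdot x$ with $|\xi|=1$, and put $K(\tau)=\int(t-\tau)^{-1}p\,d\mu$. For non-real $\tau$, integer $N\ge0$ and $-a\le c\le a$,
\begin{equation}\label{cauchy}
\tau^Ne^{ic\tau}K(\tau)=\int\frac{t^Ne^{ict}p}{t-\tau}\,d\mu .
\end{equation}
In particular, $|K(\tau)|\le Ce^{-a|\im\tau|}/|\im\tau|$.
\end{lemma}

\begin{proof}
(i) After multiplying $\mu$ by an exponential we may assume that the ball is centered at $0$. Take $b=|b_0|^2*e^{-|x|^2}$, where $\hat b_0\ne0$ is smooth and is supported in a small ball. Then $b>0$. If $F\in\E_a$, then by the Paley--Wiener--Schwartz theorem $Fb$ is a Schwartz function whose spectrum lies inside the gap. Hence $\int Fb\,d\mu=0$.

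(ii) The space $\E_a$ contains $e^{i\xi\cdot z}$ for $|\xi|\le a$ and is invariant under multiplication by polynomials. If the support were finite, a polynomial would isolate one atom.

(iii) The function $p\,(t^Ne^{ict}-\tau^Ne^{ic\tau})/(t-\tau)$ belongs to $\E_a$. For the last assertion take $N=0$ and $c=-a\operatorname{sign}\im\tau$.
\end{proof}

\begin{lemma}\label{local}
Let $\mu$ be an $a$-measure with discrete support $S$, and let $\lambda_0\in S$. There is a constant $C$ with the following property for all large $R$. If $f$ is holomorphic and bounded by $1$ in the ball $\{|z|<2R\}\subset\C^d$, and $f(\lambda)=0$ for all $\lambda\in S\setminus\{\lambda_0\}$ with $|\lambda|\le R$, then
$$|f(\lambda_0)|\le C\,2^{-aR/2}.$$
\end{lemma}

\begin{proof}
Let $n=\lfloor aR/2\rfloor$ and let $f_n$ be the Taylor polynomial of $f$ of degree $n$. The homogeneous part of $f$ of degree $k$ is bounded by $(|z|/2R)^k$. Hence $|f-f_n|\le2^{-n}$ for $|x|\le R$, and $|f_n(x)|\le2(|x|/R)^n$ for $|x|\ge R$. Put
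$$\chi_n(z)=\left(\frac{\sin\big(a\sqrt{z\cdot z}/n\big)}{a\sqrt{z\cdot z}/n}\right)^n .$$
Since $|\im\sqrt{z\cdot z}|\le|y|$, we have $\chi_n\in\E_a$. On $\R^d$ we have $|\chi_n|\le1$ and $|\chi_n(x)|\le(R/2|x|)^n$. The identity $\int\chi_nf_n\,d\mu=0$ therefore gives
$$|\mu(\{\lambda_0\})\,\chi_n(\lambda_0)\,f(\lambda_0)|\le2^{1-n}\|\mu\| .$$
Finally, $\chi_n(\lambda_0)\to1$ as $n\to\infty$.
\end{proof}

The next lemma is the standard construction of a Blaschke--Potapov product \cite{Pot}. What matters for us is that the bound does not depend on the size of the matrix.

\begin{lemma}\label{potapov}
Let $\zeta_1,\dots,\zeta_n\in\D$, not necessarily distinct, and let $w_1,\dots,w_n\in\C^M$ be row vectors. There is a holomorphic $M\times M$ matrix function $\Theta$ on $\D$ with
$$\|\Theta\|\le1,\qquad w_j\Theta(\zeta_j)=0\ \ (1\le j\le n),\qquad|\det\Theta(0)|\ge\prod_j|\zeta_j| .$$
\end{lemma}

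\begin{proof}
Put $\Theta_0=I$ and
$$\Theta_j(\zeta)=\Theta_{j-1}(\zeta)\Big(I-\Pi_j+\frac{\zeta-\zeta_j}{1-\bar\zeta_j\zeta}\,\Pi_j\Big),$$
where $\Pi_j$ is the orthogonal projection onto the span of $(w_j\Theta_{j-1}(\zeta_j))^*$. It has rank at most one, so $\Theta=\Theta_n$ has the required properties.
\end{proof}

The following two lemmas solve the gap problem on an algebraic curve.

\begin{lemma}\label{ends}
Let $\mu$ be an $a$-measure whose support $S$ is a discrete subset of an irreducible algebraic curve $\Gamma$. Then $\Gamma$ is split, and for every end $e_j$,
$$G(S_{\Gamma,j})\ge2a,\qquad D(S\cap\Gamma_j)\ge a/\pi .$$
\end{lemma}

\begin{proof}
The curves $\Gamma$ and $\overline\Gamma$ share the infinite set $S$, so they coincide. Fix an end $e$, of order $q$. Choose a unit vector $\xi\in\R^d$ such that $t=\xi\cdot z$ has a pole of order $q$ at $e$. If $e=e_j$ is real and of order one, take $\xi=v_j$. By the primitive element theorem, there is a linear form $s$ such that $t$ and $s$ generate the field of meromorphic functions on $\tG$. Let $Q(t,s)=0$ be the irreducible equation relating them, and consider the polynomial
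$$H(t,s,s')=\frac{Q(t,s)-Q(t,s')}{s-s'} .$$
For $p\in\tG$ define
$$g(p)=\sum_{\lambda\in S}\mu(\{\lambda\})\,\frac{H(t(p),s(p),s(\lambda))}{t(\lambda)-t(p)} .$$

The points of $S$ accumulate only at the ends. Hence $g$ is meromorphic on $\tG$ minus a finite set, which is a connected surface. For all but finitely many $\tau\in\C$, the fiber $t^{-1}(\tau)$ consists of non-singular points of $\Gamma$ at which $t$ is a local coordinate, and $s$ maps this fiber bijectively onto the roots of $Q(\tau,\cdot)$, which are simple. If $p$ and $\lambda$ lie in such a fiber, the numerator of the term with index $\lambda$ vanishes for $p\ne\lambda$ and equals $\partial_sQ\ne0$ for $p=\lambda$. So, apart from finitely many exceptions, the poles of $g$ are exactly the points $\lambda\in S$. They are simple, and the residues in the variable $t$ are $\mu(\{\lambda\})$ times polynomially bounded factors.

In particular $g\not\equiv0$, and by connectedness $g\not\equiv0$ near $e$. Expanding $H$ in powers of $s'$ and applying Lemma \ref{basic}(iii), we find that near $e$
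\begin{equation}\label{decay}
|g|\le C|t|^N\,\frac{e^{-a|\im t|}}{|\im t|}.
\end{equation}

Choose a coordinate $w$, $|w|>r$, near $e$, with $t=\pm w^q$. If $e$ is real, choose it so that the real points of $\Gamma$ correspond to real $w$. We will use the following remark. If a holomorphic function is $O(|w|^{N}/|\im w^q|)$ in a region, then it grows at most polynomially at the points at distance at least $1$ from the boundary. This follows by averaging the logarithm of its modulus over unit discs.

If $e$ is not real, then $g$ has no poles for large $|w|$. By the remark it is meromorphic at $w=\infty$. It decays exponentially on the ray $\arg w=\pi/2q$, so $g\equiv0$, a contradiction.

If $e$ is real and $q\ge2$, then $g$ is holomorphic and of polynomial growth in the half-plane $\im w\ge r+1$. On the ray $\arg w=\pi/2q$ it decays faster than any exponential. By the Phragm\'en--Lindel\"of principle, again $g\equiv0$. Thus $\Gamma$ is split.

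Now let $e=e_j$, so that $g$ is a meromorphic function of $t=t_j$ near $\{|t|\ge r\}$. Let $g_0$ be a meromorphic function on $\C$ that has the same zeros and poles as $g$ in $|t|>r$ and no others. Then $g/g_0=t^\ell e^{h_++h_-}$, where $\ell\in\Z$, the function $h_+$ is entire, and $h_-(\infty)=0$. The function $g_1=g_0e^{h_+}=gt^{-\ell}e^{-h_-}$ is meromorphic on $\C$ and is not identically zero. It satisfies \eqref{decay} for large $|t|$, with another $N$. Its poles are simple and lie in $S_{\Gamma,j}$, and its residues form a finite measure $\sigma$.

The difference $g_1(\tau)-\int(\tau-t)^{-1}d\sigma(t)$ is entire. By the remark it is a polynomial. It tends to zero along the imaginary axis, so it vanishes. Hence $\sigma\ne0$, and Theorem I(ii) gives $\hat\sigma=0$ on $(-a,a)$. This proves that $G(S_{\Gamma,j})\ge2a$.

By \eqref{decay}, the mean of $\log|g_1|$ over the circle $|t|=R$ is at most $-2aR/\pi+O(\log R)$. Jensen's formula gives $N_{S_{\Gamma,j}}(R)\ge2aR/\pi-O(\log R)$. Since $|\lambda|/|t_j(\lambda)|\to1$ along $\Gamma_j$, the last assertion follows.
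\end{proof}

\begin{lemma}\label{glue}
Let $\Gamma$ be a split curve and let $\Lambda\subset\R^d$ be discrete. Suppose that every $\Lambda_{\Gamma,j}$ supports an $a$-measure $\sigma_j$ on $\R$. Then $\Lambda\cap\Gamma$ supports a measure $\mu\ne0$ such that $\hat\mu(\xi)=0$ whenever $\max_j|\xi\cdot v_j|\le a$.
\end{lemma}

\begin{proof}
Put $K_j(\tau)=\int(t-\tau)^{-1}d\sigma_j(t)$. Choose a large $r$ such that no $K_j$ has zeros or poles on $|\tau|=r$. Let $U_j=\{|t_j|>r\}\ni e_j$ be the corresponding disjoint discs in $\tG$.

Consider the tuples that consist of a holomorphic $1$-form $\Omega$ near $\tG\setminus\bigcup U_j$ and holomorphic functions $h_j$ near $\overline U_j$, subject to
$$\Omega=h_j\,K_j(t_j)\,dt_j\qquad\text{near }\partial U_j .$$
These are the sections of a holomorphic line bundle on $\tG$. By the Riemann--Roch theorem, the bundle has a non-zero meromorphic section with no poles except possibly at $e_1$. For this section, the displayed formula continues $\Omega$ meromorphically to $\tG$ minus the ends. Each $h_j$ has finitely many zeros, and $|h_j|\le C|t_j|^{N-1}$ for some $N$.

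The poles of $\Omega$ are simple and lie at points of $\Lambda$. Let $\mu$ be the measure formed by the residues. It is finite because the $\sigma_j$ have finite moments. It is non-zero because they have infinite supports.

Let $c_j=\xi\cdot v_j\in[-a,a]$. By the residue theorem, $|\hat\mu(\xi)|$ is at most
$$\liminf_{\rho\to\infty}\ \sum_j\int_{|t_j|=\rho}|e^{i\xi\cdot z}\Omega|\ \le\ \liminf_{\rho\to\infty}\ \frac C\rho\sum_j\int_{|\tau|=\rho}|\tau^Ne^{ic_j\tau}K_j(\tau)|\,|d\tau| .$$
By \eqref{cauchy}, the last integrand is the modulus of the Cauchy transform of a finite measure. Its area integral over $R<|\tau|<2R$ is therefore $O(R)$. So the sum is bounded along some sequence $\rho\to\infty$, and $\hat\mu(\xi)=0$.
\end{proof}

The remaining two lemmas are needed for Theorem C. Fix a Borel function $\omega:\R^d\to[0,\infty]$ and $\e>0$. Let $u_{r,n}$ be the largest plurisubharmonic minorant of $|y|+\min(\omega_r,n)$. It increases with $n$ and decreases with $r$. Put
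\begin{equation}\label{defW}
W=\inf_{0<r<\e}\ \sup_n\,u_{r,n},\qquad\psi=|y|+\omega_\e .
\end{equation}
Then $|y|\le W\le\psi$. For $|h|\le\eta$ we have $\omega_{r+\eta}(z+h)\le\omega_r(z)$, and hence
\begin{equation}\label{shift}
u_{r+\eta,n}(z+h)\le u_{r,n}(z)+\eta .
\end{equation}
It follows that $W:\C^d\to[0,\infty]$ is upper semicontinuous. Moreover, if $r<\e$ and $T,\delta>0$, then for all large $n$
\begin{equation}\label{dini}
W\le u_{r,n}+\delta\quad\text{on the set }\{|z|\le T^2,\ u_{r,n}(z)\le T\}.
\end{equation}
Indeed, otherwise there are $n_k\to\infty$ and $z_k\to z$ such that $u_{r,n_k}(z_k)\to c\le T$ and $W(z_k)>u_{r,n_k}(z_k)+\delta$. By \eqref{shift}, $u_{r+\eta,n}(z)\le c+\eta$ for all $n$ and all $\eta>0$. Thus $W(z)\le c$, which contradicts upper semicontinuity.

A \emph{pair} $(\phi,A)$ consists of a continuous map $\phi:\overline\D\to\C^d$, holomorphic in $\D$, and a compact set $A\subset\T$, such that $W\circ\phi<\infty$ on $\T$ and $\psi\circ\phi<\infty$ on $A$. Its \emph{cost} is
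$$J(\phi,A)=\int_A\psi\circ\phi\,dm+\int_{\T\setminus A}W\circ\phi\,dm .$$
One may think of $A$ as the part of the boundary that is already in its final position.

\begin{lemma}\label{onedisc}
If $W(z)<\infty$ and $0<\delta<1$, then there is a pair $(g,B)$ with
$$g(0)=z,\qquad W\circ g<\infty\text{ on }\overline\D,\qquad m(B)>1-\delta,\qquad J(g,B)<W(z)+\delta .$$
\end{lemma}

\begin{proof}
Choose $r<\e$ with $\sup_nu_{r,n}(z)<W(z)+\delta/2$. For each $n$, Theorem II gives a disc $f$ with $f(0)=z$ and a continuous function $q$ on $\T$ such that
$$q\ge|\im f|+\min(\omega_r\circ f,n),\qquad\int q\,dm<W(z)+\delta/2 .$$
Put $h=P[q]$ and $H=h+P[|f|^{1/2}]$. Both functions are continuous on $\overline\D$. By Kolmogorov's inequality, $H(0)\le C$ with $C$ independent of $n$. Fix $T>C/\delta$. Then fix $n>T+1$ for which \eqref{dini} holds with $\delta/2$ in place of $\delta$.

Let $\Delta$ be the component of $\{\zeta\in\D:H(\zeta)<T\}$ that contains $0$. By the maximum principle it is simply connected. In $\Delta$ we have $|f|\le T^2$ and $u_{r,n}\circ f\le h<T$, so
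$$W\circ f\le h+\delta/2\quad\text{in }\Delta .$$
Choose a small $\kappa>0$ such that, for $1-\kappa\le|\zeta|<1$ and $\zeta'=\zeta/|\zeta|$,
$$q(\zeta')\le h(\zeta)+\delta/4,\qquad|f(\zeta)-f(\zeta')|\le\min(\e-r,\delta/4).$$
If such a point $\zeta$ lies in $\Delta$, then $q(\zeta')<n$. Hence $|\im f|+\omega_r\circ f\le q$ at $\zeta'$, and so
$$\psi\circ f\le h+\delta/2\quad\text{in }\Delta\cap\{|\zeta|\ge1-\kappa\}.$$

Let $\beta:\D\to\Delta$ be a conformal map with $\beta(0)=0$. Wherever a radial limit of $\beta$ lies in $\D$, the function $H\circ\beta$ tends to $T$. The set of such boundary points has measure at most $H(0)/T<\delta$. Hence, for $s<1$ close to $1$, the set $B=\{\tau\in\T:|\beta(s\tau)|\ge1-\kappa\}$ has measure greater than $1-\delta$. Put $g(\zeta)=f(\beta(s\zeta))$. Then
$$J(g,B)\le\int h(\beta(s\tau))\,dm(\tau)+\delta/2=h(0)+\delta/2<W(z)+\delta .\qedhere$$
\end{proof}

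\begin{lemma}\label{attach}
For every pair $(\phi,A)$ and $0<\delta<1$ there is a pair $(\phi',A')$ with $\phi'(0)=\phi(0)$, $A'\supset A$, and
$$|\phi'-\phi|\le\delta\text{ on }A,\qquad m(A')>1-3\delta,\qquad J(\phi',A')<J(\phi,A)+4\delta .$$
\end{lemma}

\begin{proof}
Let $\psi^\eta(z)$ and $W^\eta(z)$ be the suprema of $\psi$ and $W$ over the closed ball of radius $\eta$ about $z$. Let $J^\eta$ be the cost computed with these functions. Below, $\eta$ is always so small that $\psi^\eta$ and $W^\eta$ are bounded on the relevant compact subsets of $\{\psi<\infty\}$ and $\{W<\infty\}$. By upper semicontinuity, $J^\eta$ decreases to $J$ on every pair as $\eta\to0$.

Choose a continuous function $q>W\circ\phi$ on $\T$ with $\int(q-W\circ\phi)\,dm<\delta$. For each $\tau\in\T\setminus A$, Lemma \ref{onedisc} gives a pair $(g,B)$ and a number $\eta>0$ with $g(0)=\phi(\tau)$, $m(B)>1-\delta$ and $J^{2\eta}(g,B)<q(\tau)$. By Vitali's covering theorem, we obtain finitely many disjoint closed arcs $I_j\subset\T\setminus A$ that cover $\T\setminus A$ up to a set of measure less than $\delta$, together with data $g_j,B_j,\eta_j$ such that
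$$|\phi-g_j(0)|\le\eta_j\quad\text{and}\quad J^{2\eta_j}(g_j,B_j)<q\qquad\text{on }I_j .$$
Let $M\ge1$ bound $W^{2\eta_j}$ on $g_j(\overline\D)$ for all $j$. Choose closed arcs $I_j'$ in the interiors of the $I_j$ with $\sum m(I_j\setminus I_j')<\delta/M$. Choose $\eta\le\min(\delta,\min_j\eta_j)$ with $J^\eta(\phi,A)<J(\phi,A)+\delta$.

Let $h_j$ be an outer function with smooth positive modulus on $\T$, such that $|h_j|\le1$ everywhere, $|h_j|=1$ on $I_j'$, and $|h_j|\le\kappa$ off $I_j$. Put
$$\phi'(\zeta)=\phi(\zeta)+\sum_j\big[g_j(\zeta^Nh_j(\zeta))-g_j(0)\big],\qquad
A'=A\cup\bigcup_j\{\tau\in I_j':\tau^Nh_j(\tau)\in B_j\}.$$
If $\kappa$ is small enough, then for all $N\ge1$ we have $|\phi'-\phi|\le\eta$ on $\T\setminus\bigcup I_j$, and $|\phi'(\tau)-g_j(\tau^Nh_j(\tau))|\le2\eta_j$ on $I_j$. So $(\phi',A')$ is a pair, and $\phi'(0)=\phi(0)$.

On $I_j'$ the argument of $\tau^Nh_j(\tau)$ has derivative $N+O(1)$. The image of $m|_{I_j'}$ under this map therefore has a density that tends uniformly to $m(I_j')$ as $N\to\infty$. Hence $m(A')>1-3\delta$ for large $N$. For the same reason, the upper limit of the contribution of $I_j'$ to $J(\phi',A')$ is at most $m(I_j')J^{2\eta_j}(g_j,B_j)\le\int_{I_j}q\,dm$. The sets $I_j\setminus I_j'$ contribute less than $\delta$ in total. Altogether,
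$$\limsup_{N\to\infty}J(\phi',A')\le J^\eta(\phi,A)+2\delta<J(\phi,A)+3\delta .\qedhere$$
\end{proof}

\subsection{Main proofs}
We begin with Theorem C and then pass to Theorems B and A.

\begin{proof}[Proof of Theorem C]
(i) Let $\im\phi=P[\nu]$. Let $U$ be the singular inner function with $\log|U|=-aP[|\nu|]$, and let $g$ be the outer function with $|g|=e^{-\omega\circ\phi}$ on $\T$. For $k\ge1$, let $\mu_k$ be the image of the measure $\zeta^kUg\,dm$ under the boundary map $\phi:\T\to\R^d$. Then $\int e^\omega d|\mu_k|\le1$ and
$$\hat\mu_k(\xi)=\int_\T\zeta^k\,Uge^{i\xi\cdot\phi}\,dm .$$
The function $Uge^{i\xi\cdot\phi}$ belongs to the Nevanlinna class, and its singular factor corresponds to the measure $a|\nu|+\xi\cdot\nu$. For $|\xi|\le a$ this measure is non-negative. The function is then bounded in $\D$, and $\hat\mu_k(\xi)=0$.

Suppose that all the $\mu_k$ were zero. Then, for every $\xi$, the boundary values of $Uge^{i\xi\cdot\phi}$ would be those of an $H^\infty$ function. By the uniqueness theorem, $Uge^{i\xi\cdot\phi}\in H^\infty$. Thus $a|\nu|+\xi\cdot\nu\ge0$ for all $\xi\in\R^d$, which is impossible because $\nu\ne0$.

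(ii) We may assume that $\e<1$, and it is enough to obtain the conclusion with $\omega_{2\e}$. By Lemma \ref{basic}, we may also assume that $\mu$ is an $a$-measure with $a\le1$ and that $\int(1+|x|^2)e^\omega d|\mu|<\infty$. Define $W$ by \eqref{defW}. We claim that
\begin{equation}\label{finite}
W(z_0)<\infty\quad\text{for some }z_0\text{ with }|\im z_0|\ge3\e .
\end{equation}

Suppose not, and put $r=\e/2$. Then $u_{r,n}$ increases to $\infty$ on $\{|y|\ge3\e\}$. Let $\chi(y)$ be a smooth compactly supported function equal to $1$ for $|y|\le3\e$. Let $f(z)=e^{-(z-x_0)\cdot(z-x_0)}$, where $x_0\in\R^d$. By Theorem III there are $v_n$ with $\bar\partial v_n=f\bar\partial\chi$ and
$$\int|v_n|^2e^{-2au_{r,n}}(1+|z|^2)^{-2}\le\gamma_n^2:=\int|f\bar\partial\chi|^2e^{-2au_{r,n}} .$$
By dominated convergence, $\gamma_n\to0$.

The function $F_n=\chi f-v_n$ is entire. Since $u_{r,n}\le|y|+n$, the mean value inequality shows that $F_n\in\E_a$. Hence $\int f\,d\mu=\int v_n\,d\mu$. In the complex ball of radius $r$ about a point $x\in\R^d$, the function $v_n$ is holomorphic and $u_{r,n}\le r+\omega(x)$. Therefore
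$$|v_n(x)|\le C\gamma_n(1+|x|^2)e^{\omega(x)},$$
with $C$ independent of $n$ and $x$. Letting $n\to\infty$, we get $\int f\,d\mu=0$ for every $x_0$. This forces $\mu=0$, and \eqref{finite} is proved.

Start from the pair $\phi_0\equiv z_0$, $A_0=\emptyset$, and apply Lemma \ref{attach} repeatedly with $\delta=2^{-k}\e$, $k=1,2,\dots$. We obtain pairs $(\phi_k,A_k)$ with $\phi_k(0)=z_0$ and with costs at most $M=W(z_0)+4$. The sets $A_k$ increase and $m(A_k)\to1$. The maps $\phi_k$ converge uniformly on each of these sets, and hence almost everywhere on $\T$.

Since $|y|\le W\le\psi$, we have $\int|\im\phi_k|\,dm\le M$. By Kolmogorov's inequality the $\phi_k$ are bounded in $H^{3/4}$. So they converge in $H^{1/2}$, and locally uniformly in $\D$, to a map $\phi$. This map satisfies $\phi(0)=z_0$, and $\im\phi=P[\nu]$ for a finite measure $\nu$.

On $A_k$ we have $|\phi-\phi_k|\le\e$, and hence $\omega_{2\e}\circ\phi\le\omega_\e\circ\phi_k$. It follows that $\int\omega_{2\e}\circ\phi\,dm\le M$. In particular $|\im\phi|<2\e$ almost everywhere on $\T$. As $|\im\phi(0)|\ge3\e$, the measure $\nu$ is not absolutely continuous.
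\end{proof}

\begin{proof}[Proof of Corollary \ref{weights}]
Theorem C(i) shows that (ii) implies (i). Assume (i), and let $\phi$ be the disc given by Theorem C(ii) with $\e=1$. Write $\phi=\phi_s+\phi_a$ according to the Lebesgue decomposition of $\nu$. Then $\phi_s$ is a real singular disc. Also $\phi_a\in H^2$, since $|\im\phi_a|\le1$. Uniform continuity gives $\omega(x)\le\omega(x')+L(1+|x-x'|)$ for some $L$. Therefore
$$\omega\circ\phi_s\le\omega_1\circ\phi+L(2+|\phi_a|)\quad\text{on }\T,$$
and (ii) holds.

Now let $e^{-\omega}$ be integrable. Suppose that $f\ne0$ is orthogonal in $L^2(e^{-\omega}dx)$ to the exponentials from some ball. Then $\mu=\bar fe^{-\omega}dx$ has a spectral gap. With $b$ as in Lemma \ref{basic}, the Cauchy--Schwarz inequality gives $\int e^{\omega/2}d|b\mu|<\infty$. So (ii) holds for $\omega/2$, and hence for $\omega$.

Conversely, assume (ii) and fix $a>0$. Take $\mu$ from Theorem C(i), and choose $\chi\in C_0^\infty$ with $h=\mu*\chi\ne0$. Then $|h|\le Ce^{-\omega}$, and the bounded function $\bar he^{\omega}$ is orthogonal to $e^{i\xi\cdot x}$ for $|\xi|<a$.
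\end{proof}

\begin{proof}[Proof of Theorem B]
The conclusion for a given $a$ follows from the conclusions for all smaller values. By Lemma \ref{basic} we may therefore assume that $\mu$ is an $a$-measure. Let $\mathcal H(k)$ be the dimension of the space of restrictions to $S$ of polynomials of degree at most $k$. We will prove that
\begin{equation}\label{hilbert}
\mathcal H(k)\le C(d)\,\frac{D(S)}a\,(k+1)\qquad\text{for all }k .
\end{equation}

Fix $k$ and put $M=\mathcal H(k)$. There are points $\lambda_1,\dots,\lambda_M\in S$ and polynomials $L_1,\dots,L_M$ of degree at most $k$ with $L_i(\lambda_j)=\delta_{ij}$. Let $L=(L_1,\dots,L_M)$, regarded as a row vector. The polynomials
$$q_l(z)=z_l^{k+1}-\sum_{i=1}^M(\lambda_i)_l^{k+1}L_i(z),\qquad l=1,\dots,d,$$
vanish at $\lambda_1,\dots,\lambda_M$. Put $q=(q_1,\dots,q_d)$. Fix $R_0>\max(1,|\lambda_1|,\dots,|\lambda_M|)$ so large that
$$|q(x)|\ge\tfrac12\big(|x|/\sqrt d\big)^{k+1}\qquad\text{for }|x|\ge R_0 .$$
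For large $R$ we also have $|q(z)|<(3R)^{k+1}$ when $|z|<2R$. Put $S_R=\{\lambda\in S:R_0\le|\lambda|\le R\}$.

For a unit vector $\alpha\in\C^d$, the function
$$\zeta(z)=\frac{\alpha\cdot q(z)}{(3R)^{k+1}}$$
maps the ball $\{|z|<2R\}$ into $\D$ and sends each $\lambda_i$ to $0$. The average of $\log|\alpha\cdot w|$ over the unit sphere is $\log|w|-c_d$, where $c_d\ge0$ depends only on $d$. Averaging over $\alpha$, we can therefore choose $\alpha=\alpha(R)$ so that
\begin{equation}\label{blaschke}
\sum_{\lambda\in S_R}\log\frac1{|\zeta(\lambda)|}\le(k+1)\sum_{\lambda\in S_R}\log\frac{C_dR}{|\lambda|}\le(k+1)\,N_S(C_dR),
\end{equation}
where $C_d=6\sqrt d\,e^{c_d}$.

Lemma \ref{potapov} gives a contractive $M\times M$ matrix function $\Theta$ such that $L(\lambda)\Theta(\zeta(\lambda))=0$ for all $\lambda\in S_R$. By \eqref{blaschke},
\begin{equation}\label{detbelow}
\log|\det\Theta(0)|\ge-(k+1)\,N_S(C_dR).
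\end{equation}

On the other hand, the gap forces every entry of $\Theta(0)$ to be exponentially small. Let $p_i$ be a polynomial, independent of $R$, that equals $1$ at $\lambda_i$ and vanishes at the other points of $S\cap\{|x|<R_0\}$. Let $f_{ij}(z)$ be the $j$-th component of the row vector $p_i(z)L(z)\Theta(\zeta(z))$. This function is holomorphic for $|z|<2R$ and is bounded there by a fixed power of $R$. It vanishes at all points of $S\cap\{|x|\le R\}$ other than $\lambda_i$, and
$$f_{ij}(\lambda_i)=\Theta_{ij}(0).$$
By Lemma \ref{local}, $\log|\Theta_{ij}(0)|\le-\frac{a\log2}2R+O(\log R)$ for all $i$ and $j$. Hence
$$\log|\det\Theta(0)|\le-M\,\frac{a\log2}2\,R+O(\log R),$$
where the implied constant does not depend on $R$. Compare this with \eqref{detbelow}, divide by $R$, and pass to the lower limit as $R\to\infty$. This gives \eqref{hilbert}.

Let $V$ be the Zariski closure of $S$. If $\dim V\ge2$, then two of the coordinates are algebraically independent on $S$, so $\mathcal H(k)\ge(k+1)(k+2)/2$. This contradicts \eqref{hilbert}. Thus $\dim V\le1$.

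Let $\Gamma$ be an irreducible component of $V$. Choose a polynomial $p$ that vanishes on the other components but not identically on $\Gamma$. Then $p\mu$ is non-zero, so it is an $a$-measure supported on $S\cap\Gamma$. Its support is infinite, so $\Gamma$ is a curve. By Lemma \ref{ends}, $\Gamma$ is split, and each of its $\deg\Gamma$ branches contains a subset of $S$ of linear density at least $a/\pi$. Distinct branches of $V$ have only finitely many points in common. Summing over all branches, we obtain $D(S)\ge(a/\pi)\deg V$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $0<2a<G(\Lambda)$. By Lemma \ref{basic}, $\Lambda$ supports an $a$-measure. By Theorem B its support lies on finitely many split curves. Multiplying by a polynomial as above, we obtain an $a$-measure on $\Lambda\cap\Gamma$ for one of them. Lemma \ref{ends} gives $\min_jG(\Lambda_{\Gamma,j})\ge2a$.

Conversely, let $\Gamma$ be split and let $0<2a<\min_jG(\Lambda_{\Gamma,j})$. Then every $\Lambda_{\Gamma,j}$ supports an $a$-measure. Since $|v_j|=1$, Lemma \ref{glue} gives $G(\Lambda)\ge2a$. This proves the first formula.

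If $\Lambda$ is separated, then so is each $\Lambda_{\Gamma,j}$, because $dz/dt_j\to v_j$ at $e_j$. The second formula now follows from Theorem I.
\end{proof}

\begin{example}
We show that the discs in Corollary \ref{weights} cannot be replaced by lines. Let $L_k\subset\R^2$ be the union of the $2^k$ lines through the origin with slopes $b=\pm3^{-1}\pm\dots\pm3^{-k}$. Since $L_k\cap L_{k+1}=\{0\}$, there is a decreasing sequence $0<c_k\le1/2$ with
\begin{equation}\label{twosets}
\max\big(\dist(x,L_k),\dist(x,L_{k+1})\big)\ge c_k|x| .
\end{equation}

We construct measures $\nu_k$ on $\T$ with $2^k$ atoms, of masses $2^{-k}(1,b)$, one for each slope $b$ of $L_k$. The measure $\nu_{k+1}$ is obtained by replacing each atom of $\nu_k$ with two nearby atoms, of slopes $b\pm3^{-k-1}$. This preserves the vector mass. Let $\phi_k$ be the real singular disc with $\im\phi_k=P[\nu_k]$ and $\operatorname{Re}\phi_k(0)=0$. Its boundary stays within a bounded distance of $L_k$.

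Suppose that $\nu_k$ has been chosen. Take an annulus $\mathcal A_k=\{R_k<|x|<4R_ke^{1/c_k}\}$ beyond the previous ones, and put
$$\omega^{(k)}(x)=\min\big(\dist(x,L_k),\,\dist(x,\R^2\setminus\mathcal A_k)\big).$$
If $R_k$ is large, then $\int\omega^{(k)}\circ\phi_k\,dm<2^{-k}$. Surround the atoms of $\nu_k$ by closed arcs whose union $E_k$ satisfies $m(E_k)(1+\sup\omega^{(k)})<2^{-k}$. Require all later atoms to lie in $E_k$, and so close to their ancestors in $\nu_k$ that $|\phi_l-\phi_k|<2^{-k}$ on $\T\setminus E_k$ for all $l>k$.

The measures $\nu_k$ converge weakly to a measure of total mass $(1,0)$ supported on the null set $\bigcap E_k$. The corresponding real singular disc $\phi$ satisfies $\int\omega^{(k)}\circ\phi\,dm\le3\cdot2^{-k}$. Hence the $1$-Lipschitz weight $\omega=\sum\omega^{(k)}$ satisfies condition (ii) of Corollary \ref{weights}.

On the other hand, let $\theta$ be a unit vector. By \eqref{twosets}, for each $k$ one of the indices $l=k,k+1$ satisfies
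$$\int_0^\infty\frac{\omega^{(l)}(t\theta)}{t^2}\,dt\ge\int_{2R_l}^{2R_le^{1/c_l}}\frac{c_k}t\,dt\ge1 .$$
So the integral \eqref{logint} diverges on every line through the origin. Since $\omega$ is Lipschitz, it diverges on every line.
\end{example}

\end{document}
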